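\documentclass[12pt]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}^d}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Compressible flows with fractional viscosity]{Global weak solutions for compressible flows \\ with fractional viscosity or singular alignment}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Global finite-energy weak solutions to the isentropic compressible Navier--Stokes equations with the fractional viscosity $(-\Delta)^\alpha$ are constructed on the torus, for every $0<\alpha<1$ and for arbitrary data of finite energy. In dimensions $d=2,3$, the adiabatic exponent $\gamma$ may lie below $d/(2\alpha)$, the counterpart of the classical threshold $d/2$. In the plane, all $\gamma>1$ are covered if $\alpha\ge 3/4$. Weak solutions are also obtained for the Euler-alignment system with pressure, a strongly singular kernel, and superlinear drag. Since the velocity has less than one derivative, the continuity equation cannot be renormalized by the known theory. The proof combines instead a div-curl estimate along the heat flow with the monotonicity of the pressure. It shows that any algebraic decay of the small-scale kinetic energy forces fractional regularity of the density.
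\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the large-data existence problem for the compressible Navier--Stokes equations with fractional viscosity,
\begin{equation}\label{1.eq}
\begin{aligned}
  & \pa_t\rho+\diver(\rho u)=0, \quad
  \pa_t(\rho u)+\diver(\rho u\otimes u)+\na\rho^\gamma+(-\Delta)^\alpha u=0, \\
  & \rho(0)=\rho^0,\quad (\rho u)(0)=m^0\quad\mbox{in }\T=\R^d/{\mathbb Z}^d,
\end{aligned}
\end{equation}
where $0<\alpha<1$, $d\ge2$, and $\gamma>1$. The unknowns are the density $\rho\ge0$ and the velocity $u$. The system lies between the Euler equations with linear damping ($\alpha=0$) and the Navier--Stokes equations ($\alpha=1$).

For incompressible fluids, Leray's construction works for every $\alpha>0$; see \cite{CDD18}. For compressible fluids, one also has to identify the weak limit of the pressure. The theory of Lions \cite{Lio98} and Feireisl, Novotn\'y, and Petzeltov\'a \cite{FNP01} does this for $\alpha=1$ by means of the renormalized continuity equation \cite{DiLi89}. That equation contains products of $\diver u$ with functions of $\rho$, and the energy gives no meaning to them when $\alpha<1$. To our knowledge, the existence of finite-energy weak solutions to \eqref{1.eq} for general data has been open for all $0<\alpha<1$, $d\ge 2$, and $\gamma>1$.

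Our starting point is the work of Chen, Holzinger, J\"ungel, and Zamponi \cite{CHJZ22}. If inertia is neglected in \eqref{1.eq}, then $u=-\na(-\Delta)^{-\alpha}\rho^\gamma$, and the density solves their equation
\begin{equation}\label{1.pme}
  \pa_t\rho=\diver\big(\rho\na(-\Delta)^{-\alpha}f(\rho)\big)
\end{equation}
with $f(\rho)=\rho^\gamma$. They prove the strong convergence of approximate densities without renormalization, using only the div-curl lemma and the monotonicity and convexity properties of the nonlinearity. We develop this idea into an estimate that survives the presence of inertia, and we use it to solve the existence problem for \eqref{1.eq}.

\subsection{Problem setting}

We treat \eqref{1.eq} as a special case of
\begin{equation}\label{1.gen}
  \pa_t\rho+\diver(\rho u)=0, \quad
  \pa_t(\rho u)+\diver(\rho u\otimes u)+\na\rho^\gamma+\LL_\rho u+b\rho|u|^\ell u=0,
\end{equation}
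where $b\ge0$ and $\ell>0$ are the parameters of a drag force. The operator $\LL_\rho$ is given by
$$
  \langle\LL_\rho u,\phi\rangle=\EE_\rho(u,\phi):=\frac{c_{d,\alpha}}{2}\int_{\T}\int_{\R^d}
  W(x,y)\frac{(u(x)-u(y))\cdot(\phi(x)-\phi(y))}{|x-y|^{d+2\alpha}}dydx,
$$
and we consider two weights:
\begin{itemize}
\item[(F)] Fractional viscosity: $W=1$. The constant $c_{d,\alpha}>0$ is such that $\LL_\rho=(-\Delta)^\alpha$.
\item[(A)] Alignment: $W(x,y)=\rho(x)\rho(y)$. Then \eqref{1.gen} is the Euler-alignment system of collective dynamics with a strongly singular kernel \cite{Tad23}.
\end{itemize}
Positive constants in front of the pressure or of $\LL_\rho$ would not affect the proofs.

Let $Q=(0,T)\times\T$, let $E(\rho,u)=\int_{\T}(\frac12\rho|u|^2+\frac{1}{\gamma-1}\rho^\gamma)dx$, and let $E^0$ be the energy of the data. We call $(\rho,u)$ with $\rho\ge 0$ a {\em finite-energy weak solution} to \eqref{1.gen} if
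\begin{equation}\label{1.energy}
  E(\rho,u)(t)+\int_0^t\bigg(\EE_\rho(u,u)+b\int_{\T}\rho|u|^{2+\ell}dx\bigg)dt'\le E^0
  \quad\mbox{for a.e. }t\in(0,T),
\end{equation}
if $u\in L^2(0,T;H^\alpha(\T))$ in case (F), and if
\begin{align*}
  & \int_Q(\rho\pa_t\varphi+\rho u\cdot\na\varphi)dxdt=-\int_{\T}\rho^0\varphi(0)dx, \\
  & \int_Q\big(\rho u\cdot\pa_t\phi+\rho u\otimes u:\na\phi+\rho^\gamma\diver\phi
  -b\rho|u|^\ell u\cdot\phi\big)dxdt \\
  &\hspace{5cm}=\int_0^T\EE_\rho(u,\phi)dt-\int_{\T}m^0\cdot\phi(0)dx
\end{align*}
for all smooth $\varphi$, $\phi$ with compact support in $[0,T)\times\T$.

The solutions are obtained in three stages. For $b>0$ and $0<\delta\le1$, we first solve
\begin{equation}\label{1.approx}
\begin{aligned}
  & \pa_t\rho+\diver(\rho v)=0, \\
  & \pa_t(\rho u)+\diver(\rho u\otimes v)+\na(\rho^\gamma+\delta\rho)+\LL_\rho u+b\rho|u|^\ell u=0
\end{aligned}
\end{equation}
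by a Galerkin method with $v=u-\delta^2\na\log\rho$. The second velocity is borrowed from Brenner's model \cite{FeVa10}. We then let $\delta\to0$, and finally $b\to0$. A drag term serves a similar purpose in the theory of degenerate viscosities \cite{BrDe03,VaYu16}.

\subsection{State of the art}

For $\alpha=1$, finite-energy weak solutions were constructed for $\gamma\ge 3d/(d+2)$, $d=2,3$, in \cite{Lio98}, and the range was extended to $\gamma>d/2$ by the method of \cite{FNP01}. Bresch and Jabin \cite{BrJa18} found a quantitative compactness method that allows for nonmonotone pressures and some anisotropy. Very recently, Hong, Peng, and Zhu \cite{HPZ26} reached $\gamma>4/3$ on the three-dimensional torus; see also \cite{LiZh26}. In all these works, the velocity has a full derivative.

For $\alpha<1$, global strong solutions are known for small perturbations of constant states \cite{WaZh23}. Li, Qu, Zeng, and Zhang \cite{LQZZ22} proved by convex integration that distributional solutions are not unique. Their construction does not provide the energy inequality.

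For singular alignment, large-data global regularity is known in one dimension, both without pressure \cite{DKRT18,ShTa17} and, for $\alpha$ close to one, with pressure \cite{CDS20}. In several dimensions, the system with pressure has global solutions for small data \cite{BMTX24,CTT21}. For large data, weak solutions were obtained for smooth kernels by convex integration \cite{CFGS17}, and measure solutions were obtained in the pressureless case \cite{FaPe24}. We know of no large-data result that combines a singular kernel with a nonlinear pressure for $d\ge2$.

Finally, Chen and Glimm \cite{ChGl19} proved the convergence of the inviscid limit for compressible flows under a Kolmogorov-type hypothesis. Their hypothesis concerns both the weighted velocity and the sound speed, so it includes fractional regularity of a power of the density.

\subsection{Main results and key ideas}

The standing assumptions are:
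\begin{enumerate}
\item[(H1)] Parameters: $d\ge2$, $0<\alpha<1$, $\gamma>1$, $\ell>0$, and $T>0$ is arbitrary.
\item[(H2)] Data: $0\le\rho^0\in L^\gamma(\T)$ has mass $M>0$, and $m^0=\rho^0u^0$ with $\sqrt{\rho^0}u^0\in L^2(\T)$.
\item[(H3)] In case (A), $\gamma>2d/(d+2-2\alpha)$.
\end{enumerate}
Hypothesis (H2) says that the initial energy is finite; vacuum is allowed. Hypothesis (H3) ensures that the alignment force is a distribution. It holds for every $\gamma\ge2$.

We denote by $\Gamma_s(z)=(4\pi s)^{-d/2}e^{-|z|^2/(4s)}$ the heat kernel on $\R^d$, and we write $f_s=\Gamma_s*f$ for a periodic function $f$.

\begin{theorem}[Existence of weak solutions to \eqref{1.eq}]\label{thm.ex}
Assume (H1)--(H2) and
\begin{equation}\label{1.gamma}
  \gamma>\frac{d+(\alpha-1/2)_+}{2\alpha}-\frac1d.
\end{equation}
Then \eqref{1.eq} has a finite-energy weak solution. Moreover, there exist $\mu>0$, depending on $d,\alpha,\gamma$, and $C>0$, depending also on $M,E^0,T$, such that every finite-energy weak solution satisfies
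\begin{equation}\label{1.reg}
  \int_Q\rho^\gamma\log(1+\rho)dxdt\le C, \quad
  \|\rho-\rho_s\|_{L^1(Q)}\le Cs^{\mu}\quad\mbox{for }0<s\le1.
\end{equation}
\end{theorem}

The Sobolev embedding controls the convective term if $\gamma>d/(2\alpha)$. For $d\le4$, condition \eqref{1.gamma} is strictly weaker. If $\alpha\ge1/2$, it reads $\gamma>3/(4\alpha)$ for $d=2$ and $\gamma>5/(4\alpha)+1/6$ for $d=3$. Thus the theorem covers all $\gamma>1$ in the plane for $\alpha\ge3/4$, and the monatomic gas in three dimensions for $\alpha>5/6$. We do not claim that \eqref{1.gamma} is optimal. The second bound in \eqref{1.reg} is a smoothing effect. It has no counterpart for $\alpha=1$, where oscillations of the initial density persist \cite{Ser91}.

\begin{theorem}[Existence of weak solutions to \eqref{1.gen}]\label{thm.drag}
Assume (H1)--(H3).
\begin{enumerate}[\rm (i)]
\item If $b>0$, system \eqref{1.gen} has a finite-energy weak solution in both cases (F) and (A).
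\item In case (A) with $b=0$, the same is true after adding a positive semidefinite matrix-valued measure $R(t)$ to $\rho u\otimes u$ and the term $\frac12\tr R(t)(\T)$ to the energy. The measure $R$ vanishes on every open subset of $Q$ on which $\rho$ has a positive lower bound.
\end{enumerate}
\end{theorem}

In part (ii), we are not able to exclude a defect $R$ at the vacuum. The alignment system without drag is therefore solved only away from the vacuum.

Both theorems rest on an estimate that does not refer to any particular dissipation. We introduce the kinetic energy below the length scale $\sqrt s$,
\begin{equation}\label{1.k}
  k_s(t,x):=\min_{c\in\R^d}\big(\rho|u-c|^2\big)_s(t,x)
  =(\rho|u|^2)_s-\frac{|(\rho u)_s|^2}{\rho_s}.
\end{equation}
Up to a factor two, this is the subgrid energy of Favre filtering \cite{Alu13}.

\begin{theorem}[Regularity of the density]\label{thm.reg}
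Let $\gamma>1$, $a,\theta\in(0,1)$, $\delta\in[0,1]$, and $\Lambda>0$. Let $(\rho,u,v)$, with $\rho\ge0$ of positive mass, solve
\begin{equation}\label{1.abs}
  \pa_t\rho+\diver(\rho v)=0,\quad
  \pa_t(\rho u)+\diver(\rho u\otimes v)+\na(\rho^\gamma+\delta\rho)=F+\diver\sigma
\end{equation}
in the sense of distributions on $Q$. Suppose that
\begin{enumerate}
\item[\rm (B1)] $\esssup_t\int_{\T}(\rho|u|^2+\rho^\gamma)dx+\int_Q(\rho|v|^2+|\sigma|^2)dxdt\le\Lambda$;
\item[\rm (B2)] $F(t)$ is a weakly measurable family of distributions with $|\langle F(t),\phi\rangle|\le f(t)\|\phi\|_{C^\theta}$ for all smooth $\phi$, where $\int_0^Tfdt\le\Lambda$;
\item[\rm (B3)] $\int_Q\min\{1,\rho_s\}k_s\,dxdt\le\Lambda s^a$ for $0<s\le1$.
\end{enumerate}
Set $\kappa=\frac14\min\{a,1-\theta\}$. Then, with $C$ depending only on $d,\gamma,a,\theta,\Lambda,T$,
$$
  \int_Q\rho^\gamma\log(1+\rho)dxdt\le C,\quad
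  \|\rho-\rho_s\|_{L^1(Q)}^{\gamma+1}\le C\big(s^\kappa+\|\sigma\|_{L^2(Q)}\big)\quad\mbox{for }0<s\le1.
$$
\end{theorem}

We explain the idea. In \cite{CHJZ22}, the entropy inequality for \eqref{1.pme} gives some spatial regularity of $f(\rho)$, while the continuity equation controls $\rho$ in time. By the div-curl lemma, the oscillations of $\rho$ and $f(\rho)$ are uncorrelated, and monotonicity then rules them out. For \eqref{1.abs}, the energy gives no regularity of the pressure $P=\rho^\gamma+\delta\rho$, and the product $\rho P$ is not known to be integrable. We therefore pair $P$ with the logarithm of the {\em smoothed} density and follow
$$
  s\mapsto\int_QP_s\log(1+\rho_s)dxdt
$$
through all scales. Since $\rho_s$ solves a continuity equation with a smooth flux, the ordinary chain rule suffices. The derivative in $s$ has two parts. One has a good sign because the logarithm is concave. The other contains $\na P_s$, which we take from the momentum equation. The two inertial terms then combine into an expression that is bounded by velocity differences.

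The cancellation between the inertial terms is the one behind the effective viscous flux identity \cite{FNP01,Lio98}. Writing it in terms of increments follows Constantin, E, and Titi \cite{CET94}. Interpolation along the heat flow is a classical device, and it was recently applied to compensated compactness in \cite{GeRi26}.

To verify (B3) under condition \eqref{1.gamma}, we use Serre's inequality for positive semidefinite tensors \cite{Ser18}. As noted in \cite{HPZ26}, the viscous stress destroys the positivity. We restore it at each scale by adding a scalar pressure, which costs the term $(\alpha-1/2)_+$ in \eqref{1.gamma}.

For a sequence $(\rho_n,u_n)$, we also need that little energy is carried by large velocities:
\begin{enumerate}
\item[(B4)] $\lim_{L\to\infty}\sup_n\int_Q\rho_n|u_n|^2\mathrm{1}_{\{|u_n|>L\}}dxdt=0$.
\end{enumerate}
Theorem \ref{thm.reg} then yields a criterion for the inviscid limit which, unlike that of \cite{ChGl19}, assumes no regularity of the density.

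\begin{corollary}[Inviscid limit]\label{coro.euler}
Let $(\rho_n,u_n)$ have a common positive mass and solve \eqref{1.abs} with $v_n=u_n$, $\delta=0$, $F=0$, and $\sigma_n\to0$ in $L^2(Q)$. Suppose that (B1) and (B3) hold uniformly in $n$ and that (B4) holds. Then, for a subsequence, $\rho_n\to\rho$ in $L^\gamma(Q)$ and $\sqrt{\rho_n}u_n\to\sqrt\rho u$ in $L^2(Q)$, and $(\rho,u)$ is a distributional solution to the isentropic Euler equations.
\end{corollary}

For the classical Navier--Stokes equations with vanishing viscosity coefficients, the condition $\sigma_n\to0$ follows from the energy inequality.

Section \ref{sec.dens} contains the proofs of Theorem \ref{thm.reg} and Corollary \ref{coro.euler}. The system with drag is solved in Section \ref{sec.drag}, and the drag is removed in Section \ref{sec.b}. Two auxiliary inequalities are collected in Appendix \ref{sec.aux}.

\subsection*{Notation}

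The norm of $L^p(\T)$ is $\|\cdot\|_p$, and $p'=p/(p-1)$. We use $(u\otimes v)_{ij}=u_iv_j$ and $(\diver A)_i=\sum_j\pa_jA_{ij}$, and $\Div$ is the row-wise divergence in $(t,x)$. We abbreviate $m=\rho u$ and $\rho_{n,s}=(\rho_n)_s$. Quotients such as $|m|^2/\rho$ are set to zero on $\{\rho=0\}$. The positive constants $c$ and $C$ may differ at each occurrence, and subsequences are not relabeled.

\section{Estimates for the density}\label{sec.dens}

Until the end of Section \ref{sec.proofreg}, the assumptions of Theorem \ref{thm.reg} are in force. The mass $M$ is constant in time and bounded by $\Lambda^{1/\gamma}$. Since $\int_{\T}k_sdx\le\Lambda$, condition (B3) extends to $0<s\le2$ with a larger constant. We set
$$
  g(r)=\log(1+r),\quad p(r)=r^\gamma+\delta r,\quad P=p(\rho).
$$
Note that $g''=-(g')^2$.

\subsection{Two pointwise inequalities}

\begin{lemma}[Gradient of the heat kernel]\label{lem.kernel}
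Let $G_s=\sqrt s|\na\Gamma_s|$ and $0<s\le1$. Then $G_s\le C\Gamma_{2s}$ and
\begin{equation}\label{2.kernel}
  \frac{G_s*\rho}{1+\rho_s}\le Cs^{-\kappa}\min\{1,\rho_{2s}\},\quad
  \|\na g(\rho_s)\|_\infty\le Cs^{-1/2-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
We have
$$
  G_s(z)=\frac{|z|}{2\sqrt s}\Gamma_s(z)\le Ce^{-|z|^2/(16s)}\Gamma_{2s}(z).
$$
In particular, $G_s*\rho\le C\rho_{2s}$. Splitting the convolution at $|z|=2s^{1/2-\kappa}$ and using $\rho_{2s}\le CMs^{-d/2}$, we also obtain
$$
  G_s*\rho\le s^{-\kappa}\rho_s+CMs^{-d/2}\exp(-s^{-2\kappa}/4)\le s^{-\kappa}\rho_s+C.
$$
These two bounds give the first inequality in \eqref{2.kernel}. The second follows from it, because $|\na\rho_s|\le s^{-1/2}G_s*\rho$.
\end{proof}

\begin{lemma}[Monotonicity]\label{lem.mono}
For $r,z\ge0$, let
$$
  \Psi(r,z)=p(r)\big(g(r)-g(z)\big)-p(z)g'(z)(r-z).
$$
Then $\Psi\ge0$, and for every $0<\lambda\le1$,
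\begin{equation}\label{2.mono}
  |r-z|\le\lambda(1+r+z)+C\lambda^{-\gamma}\Psi(r,z).
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and let $r\neq z$. The function
$$
  \eta(r)=\int_0^1\frac{r\,d\tau}{1+\tau r+(1-\tau)z}
$$
is nondecreasing. It satisfies $r(g(r)-g(z))=(r-z)\eta(r)$ and $zg'(z)=\eta(z)$. Hence,
$$
  \Psi(r,z)=(r-z)\big[(r^{\gamma-1}+\delta)\eta(r)-(z^{\gamma-1}+\delta)\eta(z)\big].
$$
Let $\xi=\max\{r,z\}$. Since $\eta(\xi)\ge\xi/(1+\xi)$ and $|r^{\gamma-1}-z^{\gamma-1}|\ge\min\{1,\gamma-1\}\xi^{\gamma-2}|r-z|$, we find that
$$
  \Psi(r,z)\ge|r-z|\,|r^{\gamma-1}-z^{\gamma-1}|\,\eta(\xi)\ge c|r-z|^2\frac{\xi^{\gamma-1}}{1+\xi}.
$$
If $|r-z|\le\lambda(1+\xi)$, then \eqref{2.mono} is clear. Otherwise $\xi\ge|r-z|>\lambda$, and therefore $\Psi(r,z)\ge c\lambda^\gamma|r-z|$.
\end{proof}

\subsection{Div-curl estimate}

\begin{lemma}[Correlation of pressure and density]\label{lem.divcurl}
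The function
$$
  Y(s)=\int_Q\na P_s\cdot\na g(\rho_s)dxdt
$$
satisfies $\int_0^h|Y(s)|ds\le C(h^\kappa+\|\sigma\|_{L^2(Q)})$ for $0<h\le1$.
\end{lemma}

\begin{proof}
{\em Step 1: An identity at a fixed scale.}
Let $j=\rho v$, $K=\rho u\otimes v$, and $0<s\le1$. Convolution of \eqref{1.abs} with $\Gamma_s$ gives
$$
  \pa_t\rho_s+\diver j_s=0,\quad \pa_tm_s+\diver K_s+\na P_s=F_s+\diver\sigma_s.
$$
By (B1)--(B2), both $\rho_s$ and $m_s$ belong to $W^{1,1}(0,T;C^2(\T))$. Thus the function $J(t)=\int_{\T}m_s\cdot\na g(\rho_s)dx$ is absolutely continuous, and
$$
  J'=\int_{\T}\pa_tm_s\cdot\na g(\rho_s)dx+\int_{\T}g'(\rho_s)\diver m_s\diver j_s\,dx.
$$
We insert the equation for $m_s$ and integrate in time:
\begin{equation}\label{2.Y}
\begin{aligned}
  Y(s)&=J(0)-J(T)+\int_Q\frac{B}{1+\rho_s}dxdt+\int_QF_s\cdot\na g(\rho_s)dxdt \\
  &\phantom{xx}{}+\int_Q\diver\sigma_s\cdot\na g(\rho_s)dxdt,
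\end{aligned}
\end{equation}
where $B=\diver m_s\diver j_s-\na\rho_s\cdot\diver K_s$.

{\em Step 2: Estimate of $B$.}
Writing out the convolutions shows that
$$
  B(x)=\int_{\R^d}\int_{\R^d}\rho(y)\rho(z)\big[\na\Gamma_s(x-y)\cdot v(y)\big]
  \big[\na\Gamma_s(x-z)\cdot(u(z)-u(y))\big]dydz.
$$
For any $c\in\R^d$, we have $|u(z)-u(y)|\le|u(z)-c|+|u(y)-c|$. The Cauchy--Schwarz inequality then yields
$$
  |B|\le\frac2s(G_s*\rho)\big(G_s*(\rho|v|^2)\big)^{1/2}\big(G_s*(\rho|u-c|^2)\big)^{1/2}.
$$
We use $G_s\le C\Gamma_{2s}$ in the last two factors and minimize over $c$ at each point. By \eqref{2.kernel} and $\min\{1,\rho_{2s}\}\le\min\{1,\rho_{2s}\}^{1/2}$,
$$
  \frac{|B|}{1+\rho_s}\le Cs^{-1-\kappa}\big((\rho|v|^2)_{2s}\big)^{1/2}
  \big(\min\{1,\rho_{2s}\}k_{2s}\big)^{1/2}.
$$
It follows from (B1) and (B3) that
$$
  \int_Q\frac{|B|}{1+\rho_s}dxdt\le Cs^{-1-\kappa+a/2}\le Cs^{\kappa-1}.
$$

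{\em Step 3: The remaining terms.}
Since $m$ is bounded in $L^\infty(0,T;L^1(\T))$, estimate \eqref{2.kernel} gives $|J|\le Cs^{-1/2-\kappa}\le Cs^{\kappa-1}$. Next, $\|\phi_s\|_{C^\theta}\le Cs^{-\theta/2}\|\phi\|_\infty$ for bounded $\phi$. Choosing $\phi=\na g(\rho_s)$ and using (B2),
$$
  \bigg|\int_QF_s\cdot\na g(\rho_s)dxdt\bigg|=\bigg|\int_0^T\langle F,\phi_s\rangle dt\bigg|
  \le Cs^{-(1+\theta)/2-\kappa}\le Cs^{\kappa-1}.
$$
For the last term in \eqref{2.Y}, we observe that
$$
  \frac{d}{ds}\|\sigma_s\|_2^2=-2\|\na\sigma_s\|_2^2,\quad
  \frac{d}{ds}\int_{\T}g(\rho_s)dx=\|\na g(\rho_s)\|_2^2,\quad
  0\le\int_{\T}g(\rho_s)dx\le M.
$$
The Cauchy--Schwarz inequality in $(s,t,x)$ leads to
$$
  \int_0^1\int_Q|\diver\sigma_s||\na g(\rho_s)|dxdtds\le C(MT)^{1/2}\|\sigma\|_{L^2(Q)}.
$$
Integrating the other bounds over $0<s<h$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm.reg}}\label{sec.proofreg}

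Both $P_s$ and $\rho_s$ solve the heat equation in $(s,x)$. Integration by parts and $g''=-(g')^2$ give
$$
  \frac{d}{ds}\int_QP_sg(\rho_s)dxdt=-2Y(s)+\int_QP_s|\na g(\rho_s)|^2dxdt\ge-2Y(s).
$$
We integrate over $(s_0,h)$ and let $s_0\to0$ along a sequence for which $P_{s_0}\to P$ and $\rho_{s_0}\to\rho$ a.e. By Fatou's lemma and Lemma \ref{lem.divcurl},
\begin{equation}\label{2.key}
  \int_QPg(\rho)dxdt\le\int_QP_hg(\rho_h)dxdt+CZ,\quad Z:=h^\kappa+\|\sigma\|_{L^2(Q)}.
\end{equation}
For $h=1$, we have $\rho_h\le CM$, and the first estimate of the theorem follows.

Now let $0<h\le1$. The term of $\Psi(\rho(y),\rho_h(x))$ that is linear in $\rho(y)-\rho_h(x)$ has zero mean with respect to $\Gamma_h(x-y)dy$. Therefore, \eqref{2.key} is equivalent to
$$
  \int_Q\int_{\R^d}\Gamma_h(x-y)\Psi(\rho(y),\rho_h(x))dydxdt\le CZ.
$$
Since $\rho(y)-\rho_{2h}(y)=\int_{\R^d}\Gamma_h(x-y)(\rho(y)-\rho_h(x))dx$, Lemma \ref{lem.mono} implies that
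$$
  \|\rho-\rho_{2h}\|_{L^1(Q)}\le\int_Q\int_{\R^d}\Gamma_h(x-y)|\rho(y)-\rho_h(x)|dydxdt
  \le C\lambda+C\lambda^{-\gamma}Z.
$$
If $Z\le1$, we choose $\lambda=Z^{1/(\gamma+1)}$. If $Z>1$, we use the trivial bound $2MT$ for the left-hand side. This proves the second estimate. \qed

\subsection{Compactness}

We isolate the property of the densities that Theorem \ref{thm.reg} provides:
\begin{enumerate}
\item[(D)] $(\rho_n^\gamma)$ is equi-integrable on $Q$, and $\lim_{s\to0}\limsup_{n\to\infty}\|\rho_n-\rho_{n,s}\|_{L^1(Q)}=0$.
\end{enumerate}

\begin{lemma}[Strong convergence]\label{lem.comp}
Let $(\rho_n,u_n)$ have mass $M>0$ and energy bounded uniformly in $n$ and $t$. Suppose that (D) holds, that (B3) holds uniformly in $n$, and that each spatial Fourier coefficient of $\rho_n$ and of $m_n=\rho_nu_n$ is bounded in $W^{1,1}(0,T)$ for large $n$. Then, for a subsequence, $\rho_n\to\rho$ in $L^\gamma(Q)$, $m_n\rightharpoonup m$ weakly in $L^1(Q)$, and
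$$
  \rho_nu_n\otimes u_n\rightharpoonup^*\frac{m\otimes m}{\rho}+R\quad\mbox{in the dual of }L^1(0,T;C(\T)),
$$
where $m=0$ on $\{\rho=0\}$, $R$ is positive semidefinite, and
\begin{equation}\label{2.R}
  \int_Q\min\{1,\rho_s\}(\tr R)_s\,dxdt\le\Lambda s^a\quad\mbox{for }0<s\le1.
\end{equation}
If (B4) holds as well, then $R=0$ and $\sqrt{\rho_n}u_n\to m/\sqrt\rho$ in $L^2(Q)$.
\end{lemma}

\begin{proof}
For a subsequence, $\rho_n\rightharpoonup\rho$ in $L^\gamma(Q)$ and $m_n\rightharpoonup m$ in $L^{2\gamma/(\gamma+1)}(Q)$. By a diagonal argument, all Fourier coefficients converge for a.e.\ $t$. Thus, for fixed $s>0$, we have $\rho_{n,s}\to\rho_s$ and $m_{n,s}\to m_s$ boundedly and a.e.\ in $Q$. Together with (D), this gives $\rho_n\to\rho$ in $L^1(Q)$, and then in $L^\gamma(Q)$ by Vitali's theorem.

Let $w$ be a weak limit of $w_n=\sqrt{\rho_n}u_n$ in $L^2(Q)$. Since $\sqrt{\rho_n}\to\sqrt\rho$ in $L^2(Q)$, we have $m=\sqrt\rho w$. By convexity, any weak* limit of $w_n\otimes w_n$ dominates $w\otimes w\ge m\otimes m/\rho$. This shows that $R\ge0$.

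The functions $\rho_{n,s}$ have a positive lower bound depending only on $s$, $d$, and $M$. Using \eqref{1.k}, we can pass to the limit in (B3):
$$
  \int_Q\min\{1,\rho_s\}\bigg((\tr R)_s+\Big(\frac{|m|^2}{\rho}\Big)_s-\frac{|m_s|^2}{\rho_s}\bigg)dxdt\le\Lambda s^a.
$$
The Cauchy--Schwarz inequality gives $|m_s|^2\le\rho_s(|m|^2/\rho)_s$, and \eqref{2.R} follows.

Suppose that (B4) holds. The inequality $|w_n|^2\le L^2\rho_n+|w_n|^2\mathrm{1}_{\{|u_n|>L\}}$ shows that the limit of $|w_n|^2$ is absolutely continuous with respect to $\rho\,dxdt$. Hence, $\tr R$ is an integrable function that vanishes on $\{\rho=0\}$. Letting $s\to0$ in \eqref{2.R} and using Fatou's lemma, we obtain $R=0$. Consequently, $\|w_n\|_{L^2(Q)}\to\|w\mathrm{1}_{\{\rho>0\}}\|_{L^2(Q)}$. This forces $w=0$ on $\{\rho=0\}$ and $w_n\to w$ strongly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro.euler}]
Theorem \ref{thm.reg} gives (D), and the equations give the bounds for the Fourier coefficients. Lemma \ref{lem.comp} yields the stated convergences, which suffice to pass to the limit in every term of \eqref{1.abs}.
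\end{proof}

\section{Analysis of system \eqref{1.gen} with drag}\label{sec.drag}

In this section, we prove Theorem \ref{thm.drag} (i). Hypotheses (H1)--(H3) are assumed from now on. Let
$$
  e(r)=r\log r-r+1\ge0,\quad E^\delta=E^0+\delta\int_{\T}e(\rho^0)dx\quad\mbox{for }0\le\delta\le1.
$$
We call $(\rho,u,v)$ a {\em $\delta$-solution} if it solves \eqref{1.approx} weakly with the smoothed data $\rho^0_\delta=\Gamma_\delta*\rho^0$ and $m^0_\delta=\Gamma_\delta*m^0$, satisfies \eqref{1.energy} with $E^\delta$ in place of $E^0$, and
\begin{equation}\label{3.uv}
  \int_Q\rho|v-u|^2dxdt\le\delta E^\delta.
\end{equation}
In case (F), we again require that $u\in L^2(0,T;H^\alpha(\T))$. For $\delta=0$, the data are not smoothed, so a $0$-solution is a finite-energy weak solution to \eqref{1.gen}. Let $V_N$ be the space of real vector-valued trigonometric polynomials of degree at most $N$. If the momentum equation is required only for test functions with values in $V_N$, we speak of a $\delta$-solution {\em of order $N$}.

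\subsection{Consequences of the energy inequality}

\begin{lemma}[Uniform bounds]\label{lem.basic}
Let $(\rho,u)$ have mass $M$ and satisfy \eqref{1.energy} with right-hand side $E^1$, and let $0\le b\le b_0$. The following statements hold with constants that do not depend on $(\rho,u)$.
\begin{enumerate}[\rm (i)]
\item The force $F=-\LL_\rho u-b\rho|u|^\ell u$ satisfies (B2) for some $\theta<1$, uniformly in $b$.
\item In case (F), $\|u\|_{L^2(0,T;H^\alpha(\T))}\le C$, uniformly in $b$.
\item In case (A), condition (B3) holds with $a=\alpha$, uniformly in $b$.
\item For fixed $b>0$, conditions (B3) and (B4) hold in both cases.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We choose $\theta\in(\alpha,1)$, and in case (A) we also require that $2d/\gamma<d+2\theta-2\alpha$. This is possible by (H3). The periodization of $N_\theta(z)=\min\{1,|z|^{2\theta}\}|z|^{-d-2\alpha}$ is integrable on $\T$. In case (A), it belongs to $L^r(\T)$ with $1/r=\min\{1,2-2/\gamma\}$, and Young's inequality gives
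\begin{equation}\label{3.young}
  \int_{\T}\int_{\R^d}N_\theta(x-y)|f_1(x)f_2(y)|dydx\le C\|f_1\|_\gamma\|f_2\|_\gamma.
\end{equation}
In both cases, we infer that $\EE_\rho(\phi,\phi)\le C\|\phi\|_{C^\theta}^2$. Hence, $|\EE_\rho(u,\phi)|\le C\EE_\rho(u,u)^{1/2}\|\phi\|_{C^\theta}$. For the drag, H\"older's inequality yields
\begin{equation}\label{3.drag}
  b\int_U\rho|u|^{1+\ell}dxdt\le C\bigg(b\int_U\rho\,dxdt\bigg)^{1/(2+\ell)}\quad\mbox{for measurable }U\subset Q.
\end{equation}

(ii) Only the mean $\bar u(t)$ of $u(t)$ has to be estimated. The set $S=\{\rho(t)\ge M/2\}$ satisfies $M/2\le\|\rho(t)\|_\gamma|S|^{1/\gamma'}$, so that $|S|\ge c$. Moreover,
$$
  |S||\bar u|^2\le2\int_S|u|^2dx+2\|u-\bar u\|_2^2\le\frac4M\int_{\T}\rho|u|^2dx+C\EE_\rho(u,u).
$$

(iii) By \eqref{1.k},
$$
  2\rho_s(x)k_s(x)=\int_{\R^d}\int_{\R^d}\Gamma_s(x-y)\Gamma_s(x-z)\rho(y)\rho(z)|u(y)-u(z)|^2dydz.
$$
We integrate in $x$ and use $\Gamma_s*\Gamma_s=\Gamma_{2s}$ and $\Gamma_{2s}(z)\le Cs^\alpha|z|^{-d-2\alpha}$. This shows that $\int_{\T}\rho_sk_sdx\le Cs^\alpha\EE_\rho(u,u)$.

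(iv) We have $\int_Q\rho|u|^2\mathrm{1}_{\{|u|>L\}}dxdt\le CL^{-\ell}$, which is (B4). It remains to check (B3) in case (F). Let $u^L$ be the projection of $u$ onto the closed ball of radius $L\ge1$. We choose $c=u^L(x)$ in \eqref{1.k}:
$$
  \int_{\T}k_sdx\le2\int_{\T}\rho|u-u^L|^2dx
  +2\|\rho\|_\gamma\int_{\R^d}\Gamma_s(z)\|u^L-u^L(\cdot+z)\|_{2\gamma'}^2dz.
$$
The last norm satisfies
$$
  \|u^L-u^L(\cdot+z)\|_{2\gamma'}^2\le(2L)^{2/\gamma}\|u-u(\cdot+z)\|_2^{2/\gamma'}
  \le CL^2\big(|z|^{2\alpha}\|u\|_{H^\alpha}^2\big)^{1/\gamma'}.
$$
Thus, $\int_Qk_sdxdt\le C(L^{-\ell}+L^2s^{\alpha/\gamma'})$. The choice $L=s^{-\alpha/(4\gamma')}$ gives (B3).
\end{proof}

\subsection{Weak stability}

The next lemma is used in each of the three limits.

\begin{lemma}[Passage to the limit]\label{lem.limit}
Let $(\rho_n,u_n,v_n)$ be $\delta_n$-solutions, possibly of order $N_n\to\infty$, with drag coefficients $b_n$. Suppose that $(\delta_n,b_n)\to(\delta,b)$, that (D) holds, and that (B3) holds uniformly in $n$.
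\begin{enumerate}[\rm (i)]
\item If (B4) holds, a subsequence converges to a $\delta$-solution with drag coefficient $b$.
\item In case (A) with $\delta_n=0$ and $b=0$, a subsequence converges to a solution in the sense of Theorem \ref{thm.drag} (ii).
\end{enumerate}
\end{lemma}

\begin{proof}
By the equations and Lemma \ref{lem.basic} (i), each Fourier coefficient of $\rho_n$ and $m_n$ is bounded in $W^{1,1}(0,T)$ for large $n$. Therefore, Lemma \ref{lem.comp} applies. We set $u=m/\rho$ on $\{\rho>0\}$ and write again $w_n=\sqrt{\rho_n}u_n\rightharpoonup w$. The pressures and the initial data converge in $L^1$. In case (i), we may assume that $\rho_n\to\rho$ and $w_n\to w$ a.e., so that $u_n\to u$ a.e.\ on $\{\rho>0\}$.

{\em Step 1: Transport terms.}
By \eqref{3.uv}, a subsequence of $\zeta_n=\sqrt{\rho_n}(v_n-u_n)$ converges weakly in $L^2(Q)$ to some $\zeta$. We define $v=u+\zeta/\sqrt\rho$ on $\{\rho>0\}$. Then \eqref{3.uv} holds in the limit, and $\rho_nv_n=m_n+\sqrt{\rho_n}\zeta_n\rightharpoonup\rho v$. In case (i), $w_n$ converges strongly, whence $\rho_nu_n\otimes v_n=w_n\otimes(w_n+\zeta_n)\rightharpoonup\rho u\otimes v$. In case (ii), $\zeta_n=0$ and the limit is $\rho u\otimes u+R$.

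{\em Step 2: Drag.}
If $b=0$, the drag tends to zero in $L^1(Q)$ by \eqref{3.drag}. If $b>0$, the same estimate shows that it is equi-integrable and tends to zero in $L^1(\{\rho=0\})$. Since it converges a.e.\ on $\{\rho>0\}$, it converges in $L^1(Q)$ to $b\rho|u|^\ell u$. Its dissipation is lower semicontinuous by Fatou's lemma.

{\em Step 3: The operator $\LL_\rho$.}
In case (F), a subsequence of $(u_n)$ converges weakly in $L^2(0,T;H^\alpha(\T))$. The limit coincides with $u$ on $\{\rho>0\}$, and we use it to define $u$ on the vacuum. The linear term $(-\Delta)^\alpha u_n$ converges, and its dissipation is lower semicontinuous.

In case (A), we consider on $Q\times\R^d$ the functions
$$
  U_n=\frac{\sqrt{\rho_n(y)}w_n(x)-\sqrt{\rho_n(x)}w_n(y)}{|x-y|^{d/2+\alpha}},\quad
  \Phi_n=\frac{\sqrt{\rho_n(x)\rho_n(y)}(\phi(x)-\phi(y))}{|x-y|^{d/2+\alpha}},
$$
and we define $U$ and $\Phi$ in the same way from $\rho$ and $w$. The sequence $(U_n)$ is bounded in $L^2$. It converges weakly to $U$, as one sees by testing with bounded functions of compact support away from the diagonal. Furthermore, $|\sqrt r-\sqrt z|^2\le|r-z|$ and \eqref{3.young} imply that
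$$
  \|\Phi_n-\Phi\|_{L^2(Q\times\R^d)}^2\le C(\phi)\int_0^T\|\rho_n-\rho\|_\gamma dt\to0.
$$
Where $\rho(x)\rho(y)>0$, the numerator of $U$ equals $\sqrt{\rho(x)\rho(y)}(u(x)-u(y))$. Elsewhere, $\Phi=0$. Consequently, for $0<t\le T$,
$$
  \int_0^T\EE_{\rho_n}(u_n,\phi)dt'\to\int_0^T\EE_\rho(u,\phi)dt',\quad
  \int_0^t\EE_\rho(u,u)dt'\le\liminf_{n\to\infty}\int_0^t\EE_{\rho_n}(u_n,u_n)dt'.
$$

{\em Step 4: Conclusion.}
The limit satisfies the weak formulation for test functions with values in any $V_N$, and by density for all smooth ones. To obtain the energy inequality, we multiply it by a nonnegative test function of $t$, integrate, and let $n\to\infty$. In case (ii), the limit of the kinetic energy contains the term $\frac12\tr R(t)(\T)$.

Finally, suppose that $\rho\ge c$ on an open set. Then $\rho_s\ge c/2$ on each compact subset for small $s$. By \eqref{2.R}, $(\tr R)_s\to0$ locally in $L^1$ on this open set, so $R$ vanishes there.
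\end{proof}

\subsection{Proof of Theorem \ref{thm.drag} (i)}

We fix $b>0$.

{\em Step 1: Galerkin approximation.}
Let $0<\delta\le1$. The function $\rho^0_\delta$ is smooth and positive. Given $u\in C([0,\tau];V_N)$, the linear problem
$$
  \pa_t\rho+\diver(\rho u)=\delta^2\Delta\rho,\quad\rho(0)=\rho^0_\delta,
$$
has a unique classical solution $\rho=\rho[u]$. It is smooth in $x$ and has mass $M$. By the maximum principle, $\|\log\rho(t)\|_\infty\le\|\log\rho^0_\delta\|_\infty+\int_0^t\|\diver u\|_\infty dt'$. By Duhamel's formula, the map $u\mapsto\rho[u]\in C([0,\tau];C^1(\T))$ is Lipschitz continuous on bounded sets, with a constant of order $\sqrt\tau$ for small $\tau$.

We set $v=u-\delta^2\na\log\rho$ and denote by $\Pi_N$ the $L^2$ projection onto $V_N$. The Galerkin equation is
$$
  \Pi_N(\rho u)(t)=\Pi_Nm^0_\delta-\int_0^t\Pi_N\big(\diver(\rho u\otimes v)
  +\na(\rho^\gamma+\delta\rho)+\LL_\rho u+b\rho|u|^\ell u\big)dt'.
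$$
For positive $\rho$, the map $u\mapsto\Pi_N(\rho u)$ is invertible on $V_N$. Its inverse and the integrand are locally Lipschitz continuous in $(\rho,u)\in C^1(\T)\times V_N$. As in \cite{FNP01}, the contraction principle gives a solution on a short time interval, and this solution is $C^1$ in time.

We test the Galerkin equation with $u$ and the continuity equation with $\frac{\gamma}{\gamma-1}\rho^{\gamma-1}+\delta\log\rho-\frac12|u|^2$. The sum of the two identities is
\begin{equation}\label{3.energy}
\begin{aligned}
  \frac{d}{dt}\bigg(E(\rho,u)&+\delta\int_{\T}e(\rho)dx\bigg)+\EE_\rho(u,u)+b\int_{\T}\rho|u|^{2+\ell}dx \\
  &{}+\delta^2\int_{\T}\Big(\gamma\rho^{\gamma-2}+\frac\delta\rho\Big)|\na\rho|^2dx=0.
\end{aligned}
\end{equation}
The initial velocity is the orthogonal projection of $m^0_\delta/\rho^0_\delta$ onto $V_N$ in $L^2(\rho^0_\delta dx)$. By Jensen's inequality, the quantity under the time derivative is therefore at most $E^\delta$ at $t=0$. This proves the energy inequality. It also proves \eqref{3.uv}, since $\rho|v-u|^2=\delta^4|\na\rho|^2/\rho$.

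The nonnegative functions with mass $M$ and a given $L^\gamma$ bound form a weakly compact set, and a nonzero element of $V_N$ vanishes only on a null set. Hence, $\int_{\T}\rho|u|^2dx\ge c(N)\|u\|_{C^1}^2$. Thus $u$ stays bounded in $V_N$, and the solution extends to $[0,T]$. We have found a $\delta$-solution $(\rho_N,u_N,v_N)$ of order $N$.

{\em Step 2: Limit $N\to\infty$.}
For fixed $\delta$, identity \eqref{3.energy} bounds $\rho_N^{\gamma/2}$ in
$$
  L^\infty(0,T;L^2(\T))\cap L^2(0,T;H^1(\T))\hookrightarrow L^{2+4/d}(Q).
$$
It also bounds $\na\rho_N$ in $L^1(Q)$, so that $\|\rho_N-\rho_{N,s}\|_{L^1(Q)}\le C(\delta)\sqrt s$. This verifies (D). Conditions (B3) and (B4) hold by Lemma \ref{lem.basic} (iv), and Lemma \ref{lem.limit} (i) provides a $\delta$-solution.

{\em Step 3: Limit $\delta\to0$.}
The $\delta$-solutions satisfy \eqref{1.abs} with $\sigma=0$. By the energy inequality, \eqref{3.uv}, and Lemma \ref{lem.basic}, conditions (B1)--(B4) hold uniformly in $\delta$. Theorem \ref{thm.reg} now gives (D). By Lemma \ref{lem.limit} (i), a subsequence converges to a finite-energy weak solution to \eqref{1.gen}. \qed

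\section{Limit $b\to0$}\label{sec.b}

In case (F), the bounds of Lemma \ref{lem.basic} (iv) degenerate as $b\to0$, and we need a substitute. In Sections \ref{sec.serre} and \ref{sec.kin}, $(\rho,u)$ is an arbitrary finite-energy weak solution to \eqref{1.gen} in case (F) with $0\le b\le1$. All constants are independent of $b$.

\subsection{Higher integrability of the smoothed density}\label{sec.serre}

\begin{lemma}[Estimate of Serre type]\label{lem.high}
For every $\beta>(\alpha-1/2)_+$, there exists $C>0$ such that
$$
  \int_Q\rho_s^{\gamma+1/d}dxdt\le Cs^{-\beta/2}\quad\mbox{for }0<s\le1.
$$
\end{lemma}

\begin{proof}
{\em Step 1: A scalar bound for the viscous stress.}
Let $\bar u$ be the spatial mean of $u$, and set
$$
  \xi=(-\Delta)^{\alpha-1}(u-\bar u),\quad S=\na\xi+(\na\xi)^T-(\diver\xi)I.
$$
Then $S$ is symmetric, has zero mean, and satisfies $\diver S=\Delta\xi=-(-\Delta)^\alpha u$. We write $S=\sum_{j\ge0}S^j$, where $S^j$ contains the Fourier modes with $2^j\le|k|<2^{j+1}$. By Lemma \ref{lem.basic} (ii) and Parseval's identity,
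$$
  \|S^j_s\|_{L^2(Q)}\le C2^{j(\alpha-1)}e^{-4^js},\quad
  \|\na S^j_s\|_{L^2(Q)}\le C2^{j\alpha}e^{-4^js}.
$$
We introduce
$$
  \nu_j=2^{j(\alpha-1/2)}e^{-4^js},\quad
  q=\sum_{j\ge0}\bigg(\nu_j+\frac{|S^j_s|^2}{\nu_j}\bigg).
$$
Then $q\ge|S_s|$, so the matrix $qI-S_s$ is positive semidefinite. The Cauchy--Schwarz inequality bounds both $|S^j_s|^2$ and its gradient in $L^1(Q)$ by $C\nu_j^2$. Hence,
\begin{equation}\label{4.q}
  \|q\|_{L^1(Q)}+\|\na q\|_{L^1(Q)}\le C\sum_{j\ge0}\nu_j
  \le C\sum_{j\ge0}2^{j\beta}e^{-4^js}\le Cs^{-\beta/2}.
\end{equation}

{\em Step 2: A positive space-time tensor.}
With $P=\rho^\gamma$ and $K=\rho u\otimes u$, we define
$$
  A=\begin{pmatrix}\rho_s & m_s^T\\ m_s & K_s+(P_s+q)I-S_s\end{pmatrix}.
$$
The equations show that $\Div A=(0,\na q-b(\rho|u|^\ell u)_s)$. Since $K_s\ge m_s\otimes m_s/\rho_s$, the Schur complement of the entry $\rho_s$ is at least $P_sI$. Thus $A$ is positive semidefinite, and by Jensen's inequality,
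$$
  (\det A)^{1/d}\ge\rho_s^{1/d}P_s\ge\rho_s^{\gamma+1/d}.
$$
Let $0\le\chi\in C_0^\infty(\R^d)$ equal one on $[0,1]^d$, and let $\psi\in C_0^\infty(0,T)$ satisfy $0\le\psi\le1$ and $\int_0^T|\psi'|dt\le2$. We have $\Div(\chi\psi A)=\chi\psi\Div A+A\na_{(t,x)}(\chi\psi)$. The first component is $\chi\psi'\rho_s+\psi m_s\cdot\na\chi$, and its $L^1$ norm is at most $C$. By the energy inequality, \eqref{3.drag}, and \eqref{4.q}, the other components have $L^1$ norm at most $Cs^{-\beta/2}$. We apply Lemma \ref{lem.serre} to $\chi\psi A$ and let $\psi$ increase to one.
\end{proof}

\subsection{Estimates for the kinetic energy}\label{sec.kin}

\begin{lemma}[Bounds independent of the drag]\label{lem.kin}
If \eqref{1.gamma} holds, then (B3) and (B4) are satisfied uniformly in $b\in[0,1]$ and in the solution.
\end{lemma}

\begin{proof}
Let $r=\gamma+1/d$. By \eqref{1.gamma}, we can choose $\beta>(\alpha-1/2)_+$, $\omega$, and $\tau$ such that
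$$
  \frac{d+\beta}{r}<\omega<2\tau<2\alpha.
$$
We set $\MM(t)=\sup_{j\ge0}2^{-j\omega}\|\rho_{4^{-j}}(t)\|_\infty$. Since $\|\rho_s\|_\infty\le Cs^{-d/(2r)}\|\rho_{s/2}\|_r$ for $s\le1$, Lemma \ref{lem.high} gives
\begin{equation}\label{4.M}
  \int_0^T\MM^rdt\le C\sum_{j\ge0}2^{j(d+\beta-\omega r)}\le C.
\end{equation}

We choose $c=u(x)$ in \eqref{1.k} and apply the trace inequality of Lemma \ref{lem.trace}:
\begin{align*}
  \int_{\T}k_sdx&\le\int_{\R^d}\Gamma_s(z)\int_{\T}\rho(y)|u(y)-u(y+z)|^2dydz \\
  &\le C\MM\int_{\R^d}\Gamma_s(z)\|u-u(\cdot+z)\|_{H^\tau}^2dz
  \le Cs^{\alpha-\tau}\MM\|u\|_{H^\alpha}^2.
\end{align*}
The right-hand side need not be integrable in time. However, the left-hand side is also bounded by $2E^0$. Taking the geometric mean of the two bounds and using \eqref{4.M} and Lemma \ref{lem.basic} (ii), we obtain
$$
  \int_Qk_sdxdt\le Cs^{(\alpha-\tau)/2}\int_0^T\MM^{1/2}\|u\|_{H^\alpha}dt\le Cs^{(\alpha-\tau)/2}.
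$$
This proves (B3).

Let $p_0\in(2,3]$ be the exponent of Lemma \ref{lem.trace}. Then
\begin{align*}
  \int_{\T}\rho|u|^2\mathrm{1}_{\{|u|>L\}}dx
  &\le\min\big\{2E^0,\,CL^{2-p_0}\MM\|u\|_{H^\alpha}^{p_0}\big\} \\
  &\le CL^{(2-p_0)/3}\MM^{1/3}\|u\|_{H^\alpha}^{p_0/3}.
\end{align*}
The last two factors are bounded in $L^3(0,T)$ and $L^2(0,T)$, respectively. Integration in time gives (B4).
\end{proof}

\subsection{Proof of Theorems \ref{thm.ex} and \ref{thm.drag} (ii)}

Let $(\rho_n,u_n)$ be the solutions given by Theorem \ref{thm.drag} (i) for $b_n=1/n$. They solve \eqref{1.abs} with $v_n=u_n$, $\delta=0$, and $\sigma=0$. Conditions (B1) and (B2) hold uniformly in $n$ by the energy inequality and Lemma \ref{lem.basic} (i).

In case (F), Lemma \ref{lem.kin} gives (B3) and (B4), and Theorem \ref{thm.reg} gives (D). By Lemma \ref{lem.limit} (i), a subsequence converges to a finite-energy weak solution to \eqref{1.eq}. Lemmas \ref{lem.basic} and \ref{lem.kin} also apply to every finite-energy weak solution with $b=0$, so Theorem \ref{thm.reg} yields \eqref{1.reg} with $\mu=\kappa/(\gamma+1)$. This proves Theorem \ref{thm.ex}.

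In case (A), condition (B3) holds uniformly by Lemma \ref{lem.basic} (iii). Again, Theorem \ref{thm.reg} gives (D), and Theorem \ref{thm.drag} (ii) follows from Lemma \ref{lem.limit} (ii). \qed

\begin{appendix}
\section{Two auxiliary inequalities}\label{sec.aux}

The first inequality is due to Serre.

\begin{lemma}[Compensated integrability]\label{lem.serre}
Let $A\in L^1(\R^{1+d})$ be a compactly supported field of symmetric positive semidefinite $(1+d)\times(1+d)$ matrices. Suppose that the first component of $\Div A$ has $L^1$ norm at most $N_0>0$ and the other components have $L^1$ norm at most $N_1>0$. Then
$$
  \int_{\R^{1+d}}(\det A)^{1/d}dxdt\le C(d)N_0^{1/d}N_1.
$$
\end{lemma}

\begin{proof}
By \cite[Theorem 2.3]{Ser18}, applied on a ball containing the support, every such field satisfies
$$
  \int_{\R^{1+d}}(\det A)^{1/d}dxdt\le C(d)\|\Div A\|_{L^1(\R^{1+d})}^{1+1/d}.
$$
As in \cite{Ser18}, we rescale time. For $\lambda>0$ and $D=\operatorname{diag}(\lambda,1,\ldots,1)$, the inequality for the field $DA(t/\lambda,x)D$ reads
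$$
  \lambda^{1+2/d}\int_{\R^{1+d}}(\det A)^{1/d}dxdt\le C(\lambda^2N_0+\lambda N_1)^{1+1/d}.
$$
It remains to choose $\lambda=N_1/N_0$.
\end{proof}

The second inequality is a subcritical case of Adams' trace inequality \cite{Ada73}. We include the short proof.

\begin{lemma}[Trace inequality]\label{lem.trace}
Let $0<\omega<2\tau$. There exist $p_0\in(2,3]$ and $C>0$ with the following property. If $0\le\rho\in L^1(\T)$ satisfies $\|\rho_{4^{-j}}\|_\infty\le\MM2^{j\omega}$ for all $j\ge0$, then
$$
  \int_{\T}\rho|f|^pdx\le C\MM\|f\|_{H^\tau}^p\quad\mbox{for }f\in H^\tau(\T),\ p\in\{2,p_0\}.
$$
\end{lemma}

\begin{proof}
We write $f=\sum_{j\ge0}f^j$, where $f^0$ contains the Fourier modes with $|k|<2$ and $f^j$, $j\ge1$, those with $2^j\le|k|<2^{j+1}$. Let $\eta$ be an even Schwartz function whose Fourier transform equals one on the ball of radius two, and let $\eta^j(x)=2^{jd}\eta(2^jx)$. Then $f^j=\eta^j*f^j$, and so $|f^j|^p\le C|\eta^j|*|f^j|^p$.

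By assumption, the mass of $\rho$ in any cube of side $2^{-j}$ is at most $C\MM2^{j(\omega-d)}$. Summing over a grid of such cubes and using the decay of $\eta$, we find that $|\eta^j|*\rho\le C\MM2^{j\omega}$. Together with Bernstein's inequality, this gives
$$
  \bigg(\int_{\T}\rho|f^j|^pdx\bigg)^{1/p}\le C(\MM2^{j\omega})^{1/p}\|f^j\|_p
  \le C\MM^{1/p}2^{j(\omega/p+d/2-d/p-\tau)}\|f\|_{H^\tau}.
$$
The exponent of $2^j$ is negative for $p=2$, and hence also for some $p=p_0\in(2,3]$. Summation over $j$ proves the lemma.
\end{proof}

\end{appendix}

\end{document}
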